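# Productivity of the countable chain condition is equivalent to MA(ℵ₁)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if the square of every ccc poset is ccc, then Martin's axiom holds for $\aleph_1$ dense sets. In particular, $\mathrm{MA}_{\aleph_1}$ is equivalent to the statement that every ccc poset has Knaster's property. The proof turns a failure of stationary precaliber $\aleph_1$ into a strong colouring of pairs of countable ordinals.

## 1. Introduction

A subset of a poset is *$n$-linked* if any $n$ of its elements have a common lower bound. It is *centered* if it is $n$-linked for all $n$. Consider the following statements.

- $\mathscr K_n$: every uncountable subset of a ccc poset has an uncountable $n$-linked subset.
- $\mathscr C^2$: the product of any two ccc posets is ccc.

It is classical that
$$\mathrm{MA}_{\aleph_1}\Rightarrow\cdots\Rightarrow\mathscr K_3\Rightarrow\mathscr K_2\Rightarrow\mathscr C^2 .$$
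The statement $\mathscr K_2$ goes back to Problem 192 of Knaster and Szpilrajn in the Scottish Book. Whether $\mathscr K_2$ implies $\mathrm{MA}_{\aleph_1}$, and whether $\mathscr C^2$ implies $\mathscr K_2$, are long-standing questions. See [17], [6], [9, Question 4] and the survey [2].

### Previous results

Todorčević and Veličković [17] proved that $\mathrm{MA}_{\aleph_1}$ holds if and only if every uncountable ccc poset has an uncountable centered subset. The strongest previous result is Peng's theorem that $\mathscr K_3$ implies $\mathrm{MA}_{\aleph_1}$ [10]. In the same paper he shows that the weakening of $\mathscr K_2$ to ccc partitions of pairs does not imply $\mathrm{MA}_{\aleph_1}$.

The statement $\mathscr C^2$ was known to imply Suslin's hypothesis, the failure of CH [4], and $\mathfrak b>\aleph_1$ [15]. Extensions by a Suslin tree have been studied as possible models of $\mathscr K_2+\neg\mathrm{MA}_{\aleph_1}$ [6, 11, 13].

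### New results

We answer both questions positively.

**Theorem A.** *The following are equivalent.*

1. $\mathrm{MA}_{\aleph_1}$.
2. $\mathscr K_2$.
3. $\mathscr C^2$.
4. *The square of every ccc poset is ccc.*

A poset is *powerfully ccc* if all its finite powers are ccc. Following Aoki [1], a poset has *stationary precaliber $\aleph_1$* if every sequence of conditions indexed by a stationary subset of $\omega_1$ has a centered subsequence with stationary index set. Theorem A follows from the Todorčević–Veličković theorem and the next result.

**Theorem B.** *Suppose that some powerfully ccc poset does not have stationary precaliber $\aleph_1$. Then for every integer $\ell\ge1$ there is a poset $W$ of size $\aleph_1$ such that $W^\ell$ is ccc and $W^{\ell+1}$ is not.*

Theorem B rests on a ZFC colouring theorem. Fix a coherent sequence of injections $e_\beta:\beta\to\omega$ $(\beta<\omega_1)$. *Coherent* means that for $\alpha<\beta$ the functions $e_\alpha$ and $e_\beta{\restriction}\alpha$ differ at only finitely many points. Such a sequence exists in ZFC [16, §3.2]. For finite $a\subseteq\omega_1$ and $n<\omega$, put
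$$a[n]=\{\zeta:\ \exists\beta\in a\ (\zeta<\beta\text{ and }e_\beta(\zeta)=n)\}.$$

Let $\mathcal F$ be a nonempty family of finite subsets of $\omega_1$ that is *hereditary*, that is, closed under subsets.

- $\mathcal F$ is *narrow on* a stationary set $E\subseteq\omega_1$ if there is no stationary $X\subseteq E$ with $[X]^{<\omega}\subseteq\mathcal F$.
- A finite set $a\subseteq\omega_1$ is *$\mathcal F$-admissible* if $a[n]\in\mathcal F$ for all $n$.

We write $a<b$ for $\max a<\min b$.

**Theorem C.** *Let $\mathcal F$ be nonempty, hereditary, and narrow on a stationary set $E$. There is $c:[\omega_1]^2\to\omega$ with the following property. Suppose that*

- *$a_x$ $(x<\omega_1)$ are pairwise disjoint nonempty $\mathcal F$-admissible sets,*
- *$r_x$ $(x<\omega_1)$ are elements of a powerfully ccc poset $R$, and*
- *$j<\omega$.*

*Then there are $x,y$ such that $a_x<a_y$, the conditions $r_x,r_y$ are compatible, and $c(\alpha,\beta)=j$ for all $\alpha\in a_x$ and $\beta\in a_y$.*

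Taking $\mathcal F=[\omega_1]^{\le k}$ and $R$ trivial recovers the theorem $\mathrm{Pr}_1(\omega_1,\omega,k+1)$ of Peng and Wu [12]. Our application needs a single colouring that handles admissible sets of all finite sizes.

### Method and credits

From Aoki [1] we take the notion of stationary precaliber $\aleph_1$, in terms of which Theorem B is stated. The stationary Knaster property was used earlier by Krueger [5]. Aoki uses these notions to separate forcing axioms, whereas we prove an implication. Admissible sets are finite approximations to a decomposition of $\omega_1$ into countably many sets $X$ with $[X]^{<\omega}\subseteq\mathcal F$, in the spirit of the coding in [17]. The failure of stationary refinement supplies a strong colouring on these approximations.

The colouring uses Todorčević's walks [14] and Moore's oscillations on the lower trace [7]. Lemmas 2 and 6 adapt Moore's extension argument so that it preserves compatibility in a ccc poset. The passage from a colouring to posets with non-ccc product follows Galvin [4].

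The new ingredient is a machine that reads the oscillation points of a walk from the bottom up. Each point either accepts the current state or resets it. Admissibility provides a state $s^*$, of any desired colour, that the upper parts of the relevant walks accept. Narrowness lets us insert a point that resets to $s^*$ the states produced by the uncontrolled lower parts.

Besides textbook facts and the sequence $(e_\beta)$, we use two published theorems. One is the Todorčević–Veličković theorem stated above. The other is Parovičenko's theorem [8] that every Boolean algebra of size at most $\aleph_1$ embeds into $\mathcal P(\omega)/\mathrm{fin}$.

## 2. Three preliminary lemmas

Limit ordinals are nonzero, and $(\gamma,\delta)$ and $[\gamma,\delta)$ denote intervals of ordinals. By coherence, $\{e_\beta{\restriction}\gamma:\gamma\le\beta<\omega_1\}$ is countable for every $\gamma<\omega_1$.

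**Lemma 1.** *Let $P$ be a ccc poset.*

(a) *In any sequence $(p_\nu)_{\nu<\omega_1}$ in $P$, some $p_\nu$ is compatible with $p_\mu$ for infinitely many $\mu<\nu$.*

(b) *In any sequence $(p_\nu)_{\nu\in S}$ in $P$ with $S$ stationary, some $p_\nu$ is compatible with $p_\mu$ for stationarily many $\mu\in S$.*

*Proof.* (a) Otherwise, for each limit $\nu$, the indices $\mu<\nu$ with $p_\mu$ compatible with $p_\nu$ are bounded below $\nu$. By pressing down, one bound works for a stationary set of $\nu$. This set indexes an antichain.

(b) Otherwise, for each $\nu\in S$ choose a club $D_\nu$ containing no $\mu\in S$ with $p_\mu$ compatible with $p_\nu$. The diagonal intersection of these clubs meets $S$ in a stationary set, which indexes an antichain. ∎

**Lemma 2.** *Let $S\subseteq\omega_1$ be uncountable and let $(\rho^\delta)_{\delta\in S}$ be a sequence in a ccc poset. There is $\gamma^*<\omega_1$ with the following property. Whenever $\delta\in S\setminus\gamma^*$, $\gamma^*\le\varepsilon<\omega_1$, $L\subseteq[\gamma^*,\varepsilon)$ is finite and $n<\omega$, there is $\delta^*\in S$ such that*

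- *$\delta^*>\varepsilon$,*
- *$\rho^{\delta^*}$ is compatible with $\rho^\delta$, and*
- *$e_{\delta^*}(\xi)>n$ for all $\xi\in L$.*

*Proof.* Suppose not. For $\nu<\omega_1$, recursively choose $\gamma_\nu$ greater than all $\varepsilon_\mu$ $(\mu<\nu)$, and a counterexample $(\delta_\nu,\varepsilon_\nu,L_\nu,n_\nu)$ for $\gamma^*=\gamma_\nu$. The sets $L_\nu$ are pairwise disjoint, and $\delta_\nu>\varepsilon_\mu$ for $\mu<\nu$. Passing to a subsequence, assume that $n_\nu=n$ for all $\nu$.

By Lemma 1(a), some $\rho^{\delta_\nu}$ is compatible with $\rho^{\delta_\mu}$ for infinitely many $\mu<\nu$. For each such $\mu$ there must be $\xi\in L_\mu$ with $e_{\delta_\nu}(\xi)\le n$. This contradicts the injectivity of $e_{\delta_\nu}$. ∎

**Lemma 3.** *Let $\mathcal F$ be nonempty, hereditary and narrow on $E$. If $Z\subseteq E$ is stationary and $1\le k<\omega$, then some finite $H\subseteq Z$ is not a union of $k$ members of $\mathcal F$.*

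*Proof.* Suppose not. For finite $H\subseteq Z$, consider the set of $f:Z\to k$ such that $f^{-1}(i)\cap H\in\mathcal F$ for all $i<k$. These sets are nonempty and closed in $k^Z$, and they decrease as $H$ increases. By compactness some $f$ belongs to all of them. One fibre of $f$ is stationary, contradicting narrowness. ∎

## 3. The colouring

Fix $\mathcal F$ and $E$ as in Theorem C.

### Walks, signals and marks

For $0<\beta<\omega_1$ fix $C_\beta\subseteq\beta$ with $0\in C_\beta$. We take $C_{\xi+1}=\{0,\xi\}$, and for limit $\beta$ we take $C_\beta$ cofinal in $\beta$ of order type $\omega$.

Let $0<\varepsilon<\beta$. The *walk from $\beta$ to $\varepsilon$* is the sequence $\beta=\beta_0>\beta_1>\dots>\beta_w=\varepsilon$ given by $\beta_{i+1}=\min(C_{\beta_i}\setminus\varepsilon)$. For $i<w$ put
$$\lambda_i(\varepsilon,\beta)=\max\bigcup_{i'\le i}(C_{\beta_{i'}}\cap\varepsilon).$$
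Let $L(\varepsilon,\beta)=\{\lambda_i(\varepsilon,\beta):i<w\}$. This is a finite subset of $\varepsilon$ with least element $\max(C_\beta\cap\varepsilon)$.

Now let also $\varepsilon\le\alpha<\omega_1$. We impose no order relation between $\alpha$ and $\beta$. The *signal sequence* $\sigma(\varepsilon;\alpha,\beta)=(\sigma_i)_{i<w}$ is the nonempty binary sequence defined by
$$\sigma_i=0\iff e_\alpha(\lambda_i(\varepsilon,\beta))=e_\beta(\lambda_i(\varepsilon,\beta)).$$
The set of *marks* is
$$M(\varepsilon;\alpha,\beta)=\{\beta_i:\ 0<i<w,\ \sigma_{i-1}\ne\sigma_i\}\subseteq(\varepsilon,\beta).$$

### Tests

Call a finite set $D\subseteq\omega\times\omega_1$ *good* if $\{\zeta:(n,\zeta)\in D\}\in\mathcal F$ for every $n$. There are sets $B_{n,\zeta}\subseteq\omega$ such that for every finite $D\subseteq\omega\times\omega_1$,
$$\bigcap_{(n,\zeta)\in D}B_{n,\zeta}\text{ is infinite}\iff D\text{ is good}.\tag{1}$$
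Here the empty intersection is $\omega$.

To see this, let $\mathcal G$ be the set of good sets, and let $U_{n,\zeta}=\{D\in\mathcal G:(n,\zeta)\in D\}$. Since $\mathcal G$ is hereditary, $\bigcap_{(n,\zeta)\in D}U_{n,\zeta}$ is nonempty exactly when $D$ is good. The sets $U_{n,\zeta}$ generate a subalgebra of $\mathcal P(\mathcal G)$ of size at most $\aleph_1$. Embed it into $\mathcal P(\omega)/\mathrm{fin}$ by Parovičenko's theorem, and let $B_{n,\zeta}$ represent the image of $U_{n,\zeta}$.

### The machine

A *state* is a pair $(t,j)\in\Sigma=\omega\times\omega$. Its *height* is $t$ and its *colour* is $j$. Split $E$ into countably many stationary sets to obtain $h:\omega_1\to\Sigma$ such that $E\cap h^{-1}(s)$ is stationary for every state $s$.

The pair $(n,\zeta)$ *accepts* the state $(t,j)$ if $t\in B_{n,\zeta}$ and $t$ is at least the height of $h(\zeta)$. Define $T_{n,\zeta}:\Sigma\to\Sigma$ by
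$$T_{n,\zeta}(s)=\begin{cases}s&\text{if }(n,\zeta)\text{ accepts }s,\\ h(\zeta)&\text{otherwise.}\end{cases}$$
In both cases,
$$\operatorname{height}(T_{n,\zeta}(s))\ge\operatorname{height}(h(\zeta)).\tag{2}$$

If $M(\varepsilon;\alpha,\beta)=\{\zeta_1<\dots<\zeta_p\}$, put
$$\Phi(\varepsilon;\alpha,\beta)=T_{e_\beta(\zeta_p),\zeta_p}\circ\dots\circ T_{e_\beta(\zeta_1),\zeta_1}.$$
Thus the least mark acts first. If there are no marks, $\Phi(\varepsilon;\alpha,\beta)$ is the identity.

**Definition.** For $0<\alpha<\beta<\omega_1$, let $c(\alpha,\beta)$ be the colour of the state $\Phi(\alpha;\alpha,\beta)(0,0)$. Let $c(0,\beta)=0$.

## 4. Stationary systems

In Sections 4 and 5, fix $(a_x)$, $R$, $(r_x)$ and $j$ as in Theorem C. Passing to an uncountable subfamily, assume that all $a_x$ have the same size $k$. Write $a_x(i)$ for the $i$-th element of $a_x$, where $i<k$.

A *configuration at* a countable limit ordinal $\delta$ is a pair $(x,\vec y)$, where $\vec y=(y_m)_{m<N}$ and $1\le N<\omega$, such that:

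- all elements of $a_x$ and of the sets $a_{y_m}$ are greater than $\delta$;
- $r_x$ is compatible with $r_{y_m}$ for each $m<N$.

We do not require the conditions $r_{y_m}$ to be compatible with one another. The number $N$ is the *width*. The elements of $a_x$ are the *lower points*, and the elements of $\bigcup_m a_{y_m}$ are the *upper points*. These names refer to their eventual roles, not to their present order.

The configuration *ends in* $v\in\{0,1\}$ if $\sigma(\delta;\alpha,\beta)$ has last term $v$ for every lower point $\alpha$ and upper point $\beta$. It is *flat* if $e_\beta(\delta)$ has the same value for all upper points $\beta$.

A *system* is a sequence $(x^\delta,\vec y^{\,\delta})_{\delta\in S}$, where $S$ is a stationary set of limit ordinals and $(x^\delta,\vec y^{\,\delta})$ is a configuration at $\delta$. It is *uniform* if there are $N$ and $\gamma<\gamma'<\min S$ such that for all $\delta\in S$:

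- **(U1)** the configuration at $\delta$ has width $N$;
- **(U2)** $L(\delta,\beta)\subseteq\gamma+1$ for each of its upper points $\beta$;
- **(U3)** $e_\beta$ agrees with $e_\delta$ on $(\gamma,\delta)$ for each of its lower or upper points $\beta$;
- **(U4)** for each $i<k$, the function $e_{a_{x^\delta}(i)}{\restriction}(\gamma+1)$ does not depend on $\delta$;
- **(U5)** $C_\delta\cap(\gamma,\gamma')\ne\emptyset$.

**Lemma 4.** *Every system has a uniform restriction to a stationary subset.*

*Proof.* Each $L(\delta,\beta)$ is a finite subset of $\delta$. Together with coherence, this gives for each $\delta\in S$ some $\gamma<\delta$ satisfying (U2) and (U3). Press down to make $\gamma$ constant. There are then countably many possibilities for the data in (U1) and (U4), so we can make these constant too. Finally, press down on $\delta\mapsto\min(C_\delta\setminus(\gamma+1))+1$ to obtain $\gamma'$. ∎

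Given a uniform system, choose $\rho^\delta\in R^N$ such that $\rho^\delta(m)$ is below both $r_{x^\delta}$ and $r_{y^\delta_m}$. Write $\delta^*\sim\delta$ if $\rho^{\delta^*}$ and $\rho^\delta$ are compatible. The poset $R^N$ is ccc, and
$$\delta^*\sim\delta\ \Longrightarrow\ r_{x^{\delta^*}}\text{ is compatible with }r_{y_m^\delta}\text{ for every }m<N.\tag{3}$$

The next lemma combines the lower points of one configuration with the upper points of another.

**Lemma 5.** *Consider a uniform system. Let $\delta,\delta^*\in S$ and $i<k$. Put $\alpha=a_{x^\delta}(i)$ and $\alpha^*=a_{x^{\delta^*}}(i)$, and let $\beta$ be an upper point at $\delta$. Suppose that $\gamma'\le\varepsilon<\delta$ and $\varepsilon\le\alpha^*$. Then:*

(a) *$L(\varepsilon,\delta)\subseteq(\gamma,\varepsilon)$.*

(b) *The walk from $\beta$ to $\varepsilon$ is the walk from $\beta$ to $\delta$ followed by the walk from $\delta$ to $\varepsilon$, and*
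$$\sigma(\varepsilon;\alpha^*,\beta)=\sigma(\delta;\alpha,\beta)^\frown\sigma(\varepsilon;\alpha^*,\delta).$$

(c) *$M(\varepsilon;\alpha^*,\beta)=M(\varepsilon;\alpha^*,\delta)\cup J\cup M(\delta;\alpha,\beta)$. Here $J=\{\delta\}$ if the last term of $\sigma(\delta;\alpha,\beta)$ differs from the first term of $\sigma(\varepsilon;\alpha^*,\delta)$, and $J=\emptyset$ otherwise.*

(d) *If the configuration at $\delta$ ends in $v'$ and $\sigma(\varepsilon;\alpha^*,\delta)$ is constantly $v$, then*
$$\Phi(\varepsilon;\alpha^*,\beta)=\begin{cases}\Phi(\delta;\alpha,\beta)&\text{if }v=v',\\ \Phi(\delta;\alpha,\beta)\circ T_{e_\beta(\delta),\delta}&\text{if }v\ne v'.\end{cases}\tag{4}$$

*Proof.* By (U5), $\max(C_\delta\cap\varepsilon)>\gamma$. This gives (a).

Let $\beta_0>\dots>\beta_w=\delta$ be the walk from $\beta$ to $\delta$. For $p<w$, (U2) gives $C_{\beta_p}\cap\delta\subseteq\gamma+1\subseteq\varepsilon$. Hence the walk from $\beta$ to $\varepsilon$ begins with $\beta_0,\dots,\beta_w$, and
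$$\lambda_p(\varepsilon,\beta)=\lambda_p(\delta,\beta)\le\gamma\qquad(p<w).$$
By (U4), $e_{\alpha^*}$ and $e_\alpha$ agree at these points. So the first $w$ signals form $\sigma(\delta;\alpha,\beta)$.

The rest of the walk is the walk from $\delta$ to $\varepsilon$. By (a),
$$\lambda_{w+p}(\varepsilon,\beta)=\lambda_p(\varepsilon,\delta)\in(\gamma,\varepsilon).$$
By (U3), $e_\beta$ and $e_\delta$ agree at these points. So the remaining signals form $\sigma(\varepsilon;\alpha^*,\delta)$. This proves (b).

Part (c) follows from (b). Part (d) follows from (c), because in that case $M(\varepsilon;\alpha^*,\delta)$ is empty, and every element of $M(\delta;\alpha,\beta)$ is greater than $\delta$. ∎

**Lemma 6.** *Let $(x^\delta,\vec y^{\,\delta})_{\delta\in S}$ be a system and let $v\in\{0,1\}$. For every sufficiently large countable limit $\varepsilon$ there are $\delta,\delta^*\in S$ above $\varepsilon$ such that:*

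(i) *$(x^{\delta^*},\vec y^{\,\delta})$ is a flat configuration at $\varepsilon$ that ends in $v$.*

(ii) *If the given configuration at $\delta$ ends in $v'$, then (4) holds for every upper point $\beta$ and every $i<k$, with $\alpha=a_{x^\delta}(i)$ and $\alpha^*=a_{x^{\delta^*}}(i)$.*

*Proof.* By Lemma 4 we may assume that the system is uniform. We claim that for every large limit $\varepsilon\ge\gamma'$ there are $\delta^*\sim\delta$ in $S$, both above $\varepsilon$, such that $\sigma(\varepsilon;\alpha^*,\delta)$ is constantly $v$ for all $\alpha^*\in a_{x^{\delta^*}}$.

If $v=0$, take any $\delta^*=\delta\in S$ above $\varepsilon$. The claim follows from (U3) and Lemma 5(a).

Suppose $v=1$. Let $\gamma^*$ be given by Lemma 2 for $(\rho^\delta)_{\delta\in S}$. By pressing down, find $\gamma''<\omega_1$ and a stationary $S'\subseteq S\setminus(\gamma^*+1)$ such that $C_\delta\cap[\gamma^*,\gamma'')\neq\emptyset$ for all $\delta\in S'$. Given $\varepsilon\ge\max(\gamma',\gamma'')$, choose $\delta\in S'$ above $\varepsilon$. Then $L=L(\varepsilon,\delta)$ is contained in both $[\gamma^*,\varepsilon)$ and $(\gamma,\varepsilon)$.

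Lemma 2 gives $\delta^*\in S$ above $\varepsilon$ such that $\delta^*\sim\delta$ and $e_{\delta^*}(\xi)>\max e_\delta[L]$ for all $\xi\in L$. By (U3), $e_{\alpha^*}$ agrees with $e_{\delta^*}$ on $L$ for every $\alpha^*\in a_{x^{\delta^*}}$. This proves the claim.

By (3), $(x^{\delta^*},\vec y^{\,\delta})$ is a configuration at $\varepsilon$. It is flat because (U3) gives $e_\beta(\varepsilon)=e_\delta(\varepsilon)$ for every upper point $\beta$. It ends in $v$ by Lemma 5(b). Part (ii) is Lemma 5(d). ∎

Choosing one such configuration for every large limit $\varepsilon$ gives a new system. We call it a *$v$-extension* of the original one. Its index set contains all sufficiently large countable limit ordinals, so it meets each $E\cap h^{-1}(s)$ in a stationary set.

If the original configurations already end in $v$, then by (4) a $v$-extension leaves the maps $\Phi$ unchanged. This allows us first to make a parameter constant on a stationary set, and then to prescribe $h$ on the index set in terms of that parameter.

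## 5. Proof of Theorem C

### Step 1. A fixed state of colour $j$

For each countable limit $\delta$ choose $x$ with $\min a_x>\delta$. This is possible because the sets $a_x$ are pairwise disjoint. The configurations $(x,(x))$ form a system of width 1. Pass to a 1-extension, so that all configurations end in 1.

Let $(x,(y))$ be the resulting configuration at $\delta$, and put
$$D=\{(e_\beta(\zeta),\zeta):\ \alpha\in a_x,\ \beta\in a_y,\ \zeta\in M(\delta;\alpha,\beta)\}.$$
For each $n$ we have $\{\zeta:(n,\zeta)\in D\}\subseteq a_y[n]$. Since $a_y$ is admissible, $D$ is good. By (1), we can choose $t_\delta\in\bigcap_{(n,\zeta)\in D}B_{n,\zeta}$ so large that every member of $D$ accepts $(t_\delta,j)$. Then $\Phi(\delta;\alpha,\beta)$ fixes $(t_\delta,j)$ for all $\alpha\in a_x$ and $\beta\in a_y$.

Restrict to a stationary set on which $t_\delta$ has a constant value $t$, and put $s^*=(t,j)$. Take another 1-extension and restrict it to $E\cap h^{-1}(s^*)$. Its configurations are flat. Restricting further, we obtain a uniform system $(x^\eta,(y^\eta))_{\eta\in S_1}$ with $S_1\subseteq E$, and an integer $n$, such that for every $\eta\in S_1$:

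- the configuration at $\eta$ ends in 1;
- $h(\eta)=s^*$;
- $e_\beta(\eta)=n$ for every upper point $\beta$;
- $\Phi(\eta;\alpha,\beta)(s^*)=s^*$ for every lower point $\alpha$ and upper point $\beta$.

### Step 2. Resetting all sufficiently high states

For $q<\omega$, call a configuration $(x,\vec y)$ at $\varepsilon$ *$q$-synchronizing* if the following holds.

> For any states $s_0,\dots,s_{k-1}$ of height at least $q$, there is $m$ such that $\Phi(\varepsilon;a_x(i),\beta)(s_i)=s^*$ for all $i<k$ and all $\beta\in a_{y_m}$.

Let $\gamma$, $\gamma'$ and $\sim$ belong to the uniform system on $S_1$, and fix a countable limit $\varepsilon\ge\gamma'$. We construct a configuration at $\varepsilon$ that ends in 0 and is $q$-synchronizing for some $q$.

Choose a stationary $Z\subseteq S_1\setminus(\varepsilon+1)$ on which $e_\eta{\restriction}\varepsilon$ is constant. By Lemma 1(b), there is $\delta^*\in Z$ such that $Z'=\{\eta\in Z:\delta^*\sim\eta\}$ is stationary. By Lemma 3, there is a finite set $H=\{\eta_m:m<N\}\subseteq Z'$ that is not a union of $k$ members of $\mathcal F$. It is nonempty because $\emptyset\in\mathcal F$. Put
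$$x=x^{\delta^*},\qquad y_m=y^{\eta_m}\quad(m<N).$$
By (3), $(x,\vec y)$ is a configuration at $\varepsilon$.

For $i<k$ and $m<N$, the functions $e_{a_x(i)}$, $e_{\delta^*}$ and $e_{\eta_m}$ agree on $(\gamma,\varepsilon)$. By Lemma 5(a), $\sigma(\varepsilon;a_x(i),\eta_m)$ is therefore constantly 0. By Lemma 5(b) and (d), the new configuration ends in 0, and
$$\Phi(\varepsilon;a_x(i),\beta)=\Phi(\eta_m;a_{x^{\eta_m}}(i),\beta)\circ T_{n,\eta_m}\qquad(\beta\in a_{y_m}).\tag{5}$$

If $H'\subseteq H$ and $H'\notin\mathcal F$, then $\bigcap_{\eta\in H'}B_{n,\eta}$ is finite by (1). Choose $q$ greater than every element of these finitely many finite sets. Then
$$H_u:=\{\eta\in H:u\in B_{n,\eta}\}\in\mathcal F\qquad\text{for all }u\ge q.$$

Let $s_0,\dots,s_{k-1}$ be states of heights $u_0,\dots,u_{k-1}\ge q$. By the choice of $H$, some $\eta_m$ lies outside $H_{u_0}\cup\dots\cup H_{u_{k-1}}$. The pair $(n,\eta_m)$ accepts none of the states $s_i$, so
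$$T_{n,\eta_m}(s_i)=h(\eta_m)=s^*\qquad(i<k).$$
By (5) and Step 1, $\Phi(\varepsilon;a_x(i),\beta)(s_i)=s^*$ for all $i<k$ and $\beta\in a_{y_m}$. Thus the configuration is $q$-synchronizing.

Do this for every countable limit $\varepsilon\ge\gamma'$, and restrict to a stationary set on which $q$ is constant. We obtain a system of $q$-synchronizing configurations that end in 0.

### Step 3. Resetting all states

Take a 0-extension of the system from Step 2. Its configurations are flat and end in 0. By (4), they are still $q$-synchronizing. Restrict to the indices $\theta$ with $h(\theta)=(q,0)$, and then take a 1-extension.

Consider a configuration $(x,\vec y)$ at $\varepsilon$ in this last system. By (4), there is a flat $q$-synchronizing configuration $(x',\vec y)$ at some $\theta$ with $h(\theta)=(q,0)$ such that
$$\Phi(\varepsilon;a_x(i),\beta)=\Phi(\theta;a_{x'}(i),\beta)\circ T_{n',\theta}$$
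for all $i<k$ and all upper points $\beta$. Here $n'=e_\beta(\theta)$, which does not depend on $\beta$.

By (2), every value of $T_{n',\theta}$ has height at least $q$. Hence $(x,\vec y)$ is 0-synchronizing.

By Lemma 4, we now have a uniform system $(x^\delta,\vec y^{\,\delta})_{\delta\in S}$ whose configurations are flat, end in 1, and are 0-synchronizing. From now on $\gamma$, $\gamma'$, $N$ and $\sim$ refer to this system.

### Step 4. The monochromatic pair

Choose an uncountable subset of $S$ in which $\delta^*<\delta$ implies $\max a_{x^{\delta^*}}<\delta$. Since $R^N$ is ccc, this subset contains $\delta^*<\delta$ with $\delta^*\sim\delta$. For $i<k$ put
$$\alpha_i^*=a_{x^{\delta^*}}(i),\qquad \alpha_i=a_{x^\delta}(i).$$
Then $\gamma'<\delta^*<\alpha_i^*<\delta$, so Lemma 5 applies with $\varepsilon=\alpha_i^*$. For every upper point $\beta$ at $\delta$, it gives
$$M(\alpha_i^*;\alpha_i^*,\beta)=M(\alpha_i^*;\alpha_i^*,\delta)\cup J_i\cup M(\delta;\alpha_i,\beta).$$
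The set $J_i\subseteq\{\delta\}$ does not depend on $\beta$, because the configuration at $\delta$ ends in 1.

For $\zeta\in M(\alpha_i^*;\alpha_i^*,\delta)\cup J_i$, the value $e_\beta(\zeta)$ does not depend on $\beta$ either. For $\zeta<\delta$ this follows from (U3), and for $\zeta=\delta$ it is flatness. So the machine, started at $(0,0)$, leaves these marks in a state $s_i$ that does not depend on $\beta$. That is,
$$\Phi(\alpha_i^*;\alpha_i^*,\beta)(0,0)=\Phi(\delta;\alpha_i,\beta)(s_i)$$
for every upper point $\beta$ at $\delta$.

The configuration at $\delta$ is 0-synchronizing. Hence there is $m$ such that the right-hand side equals $s^*$ for all $i<k$ and all $\beta\in a_{y^\delta_m}$.

Put $x=x^{\delta^*}$ and $y=y_m^\delta$. Then $\max a_x<\delta<\min a_y$, and $r_x,r_y$ are compatible by (3). Since $s^*$ has colour $j$, we have $c(\alpha,\beta)=j$ for all $\alpha\in a_x$ and $\beta\in a_y$. This proves Theorem C. ∎

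## 6. Proofs of Theorems B and A

Let $P$ be a powerfully ccc poset without stationary precaliber $\aleph_1$. Fix a stationary set $E$ and a sequence $(p_\zeta)_{\zeta\in E}$ with no centered subsequence indexed by a stationary set. Choose $p_\zeta\in P$ arbitrarily for $\zeta\in\omega_1\setminus E$.

Let $\mathcal F_1$ consist of the finite $F\subseteq\omega_1$ such that $\{p_\zeta:\zeta\in F\}$ has a lower bound. For $d\ge1$, let $\mathcal F_d$ consist of the unions of $d$ members of $\mathcal F_1$. These families are hereditary and contain all singletons. The family $\mathcal F_1$ is narrow on $E$. By Lemma 3, so is every $\mathcal F_d$.

Let $Q$ be the set of $\mathcal F_2$-admissible finite sets, ordered by reverse inclusion. It is hereditary, so $a,b\in Q$ are compatible exactly when $a\cup b\in Q$. It contains all singletons, because each $e_\beta$ is injective.

**Lemma 7.** *$Q$ is powerfully ccc.*

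*Proof.* We first show that for every finite $a$, we have $|a[n]|\le1$ for all but finitely many $n$. Suppose that $|a[n]|\geq 2$. Then there are $\beta<\beta'$ in $a$ and $\zeta\ne\zeta'$ with $e_\beta(\zeta)=n=e_{\beta'}(\zeta')$. Injectivity of $e_{\beta'}$ gives $e_{\beta'}(\zeta)\ne e_\beta(\zeta)$. By coherence there are only finitely many such $\zeta$, and hence only finitely many such $n$.

For $1\le w<\omega$, let
$$Q^{(w)}=\{a\in Q:\ |a[n]|\le1\text{ for all }n\ge w\}.$$
These sets increase with $w$ and cover $Q$. For $a\in Q^{(w)}$ and $n<w$, write $a[n]=F^a_{n,0}\cup F^a_{n,1}$ with both pieces in $\mathcal F_1$. For each $n<w$ and $i<2$ choose a lower bound of $\{p_\zeta:\zeta\in F^a_{n,i}\}$. These lower bounds form an element $\pi_w(a)\in P^{2w}$.

Suppose that $\pi_w(a)$ and $\pi_w(b)$ are compatible. For $n<w$, both sets $F^a_{n,i}\cup F^b_{n,i}$ belong to $\mathcal F_1$, so $(a\cup b)[n]\in\mathcal F_2$. For $n\ge w$, the set $(a\cup b)[n]$ has at most two elements, so it also belongs to $\mathcal F_2$. Thus $a\cup b\in Q$.

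Any uncountable subset of $Q^\ell$ has an uncountable subset contained in $(Q^{(w)})^\ell$ for a single $w$. Apply $\pi_w$ coordinatewise. Since $P^{2w\ell}$ is ccc, two members of this subset are compatible. ∎

**Proof of Theorem B.** Fix $\ell\ge1$, and let $c$ be given by Theorem C for $\mathcal F_{2\ell}$. For $i\le\ell$, let
$$Q_i=\{a\in Q:\ c(\alpha,\beta)\not\equiv i\pmod{\ell+1}\text{ for all }\alpha<\beta\text{ in }a\},$$
ordered by reverse inclusion. Let $W$ be the disjoint sum of $Q_0,\dots,Q_\ell$. It has size $\aleph_1$.

The conditions $(\{\alpha\},\dots,\{\alpha\})$, for $\alpha<\omega_1$, form an antichain in $Q_0\times\dots\times Q_\ell$. Indeed, for $\alpha<\beta$ the singletons $\{\alpha\}$ and $\{\beta\}$ are incompatible in $Q_i$, where $i$ is the residue of $c(\alpha,\beta)$. So $W^{\ell+1}$ is not ccc.

The poset $W^\ell$ is a finite union of products $Q_{i_1}\times\dots\times Q_{i_\ell}$. It suffices to show that each of these is ccc. Fix one, and choose $j\le\ell$ outside $\{i_1,\dots,i_\ell\}$. Let
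$$r_x=(b_x^1,\dots,b_x^\ell)\qquad(x<\omega_1)$$
be distinct conditions in this product. Each set $b_x=b^1_x\cup\dots\cup b_x^\ell$ is $\mathcal F_{2\ell}$-admissible.

Passing to an uncountable subfamily, assume that the sets $b_x$ form a $\Delta$-system with root $b$, that $b_x\neq b$ for all $x$, and that for each $m$ the set $b_x^m\cap b$ does not depend on $x$. The sets $a_x=b_x\setminus b$ are nonempty, pairwise disjoint and $\mathcal F_{2\ell}$-admissible.

By Lemma 7, $R=Q^\ell$ is powerfully ccc. Theorem C gives $x,y$ such that:

- $a_x<a_y$;
- $b_x^m\cup b_y^m\in Q$ for every $m$;
- $c$ is constantly $j$ on $a_x\times a_y$.

Consider a pair from $b_x^m\cup b_y^m$. Since $b_x^m\cap b=b_y^m\cap b$, the pair either lies inside $b_x^m$, or lies inside $b_y^m$, or has one point in $a_x$ and the other in $a_y$. In the last case its colour is $j$, which is not congruent to $i_m$ modulo $\ell+1$. Hence $b_x^m\cup b_y^m\in Q_{i_m}$ for every $m$. So $r_x$ and $r_y$ are compatible in $Q_{i_1}\times\dots\times Q_{i_\ell}$. ∎

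**Proof of Theorem A.** The implications $1\Rightarrow2\Rightarrow3\Rightarrow4$ are classical.

Assume 4, and let $P$ be an uncountable ccc poset. By induction, $P^{2^n}$ is ccc for every $n$, so $P$ is powerfully ccc. By Theorem B with $\ell=1$, it has stationary precaliber $\aleph_1$. Applying this to an injective $\omega_1$-sequence in $P$ gives an uncountable centered subset of $P$. By the Todorčević–Veličković theorem, $\mathrm{MA}_{\aleph_1}$ holds. ∎

## 7. Consequences

**Corollary 8.** *$\mathrm{MA}_{\aleph_1}$ holds if and only if the square of every ccc compact Hausdorff space is ccc.*

*Proof.* The forward direction is classical. If $\mathrm{MA}_{\aleph_1}$ fails, Theorem A gives a ccc poset $W$ whose square is not ccc. The Stone space of the regular open algebra of $W$ is ccc. An uncountable antichain in $W^2$ gives uncountably many pairwise disjoint nonempty open rectangles in the square of this space. ∎

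**Corollary 9.** *Both $\mathscr C^2$ and $\mathscr K_2$ fail in every forcing extension by a Suslin tree. In particular, they fail under $\mathrm{PFA}(S)[S]$.*

*Proof.* Such an extension satisfies $\mathfrak t=\aleph_1$ (see [3] and [11, §1]), so $\mathrm{MA}_{\aleph_1}$ fails there. Apply Theorem A. ∎

Corollary 9 answers negatively the part of [11, Question 1] that concerns $\mathscr K_2$. It also strengthens the result of [13] that $\mathrm{MA}_{\omega_1}(S)[S]$ does not imply $\mathscr K_2$.

Finally, every consequence of $\mathrm{MA}_{\aleph_1}$ now follows from productivity of the ccc. Examples are $\mathfrak p>\aleph_1$, the $\aleph_1$-additivity of the null ideal, and the uniformization of all ladder system colourings.
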